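\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propose}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dr}{\mathrm{dR}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}

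\begin{document}
\title{Bi-algebraic points of period maps and arithmetic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Andr\'e--Oort theorem for the period map of an arbitrary eigenspace in the first cohomology of an abelian scheme: if this map is generically immersive and takes algebraic values at a Zariski dense set of algebraic points, then its monodromy group is an arithmetic lattice. The points in question need not be CM points. Bounding the Arakelov degree of definite eigenspaces, we show that they still have large Galois orbits. It follows that the exceptional set of an Appell--Lauricella function of ball type can be Zariski dense only when the monodromy is arithmetic, and that algebraic attractor points are not Zariski dense in the non-arithmetic Dolgachev families. These two statements had been deduced from the Zilber--Pink conjecture by Desrousseaux--Tretkoff--Tretkoff and by Lam--Tripathy.
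\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
Let $A\to S$ be an abelian scheme over a smooth irreducible variety defined over $\Qb\subset\C$. Let $W$ be a direct summand of its first cohomology which is cut out by endomorphisms with algebraic coefficients, for instance an eigenspace for the action of a number field. On the universal covering of $S$ the Hodge filtration of $W$ gives a period map
$$p_W\colon \widetilde S\longrightarrow \Gr(W_\C),\qquad s\longmapsto F^1_sW .$$
The Grassmannian is defined over $\Qb$ through singular cohomology, so we may call a point $s\in S(\Qb)$ \emph{bi-algebraic} when $p_W(s)$ is algebraic too. The principle behind the Andr\'e--Oort conjecture (see \cite{KUY2}) predicts that such points can be Zariski dense only if $p_W$ comes from a locally symmetric variety.

When $W$ is the whole cohomology, the bi-algebraic points are the CM points, by Cohen \cite{Co} and Shiga--Wolfart \cite{SW}, and the prediction is Tsimerman's theorem \cite{Ts}. For a proper summand the question goes back to Wolfart's work \cite{Wo} on the algebraic values of Gauss hypergeometric functions. There $W$ has rank two, bi-algebraic points are again CM points, and the problem was solved by Cohen--W\"ustholz \cite{CW} and Edixhoven--Yafaev \cite{EY}. In higher rank a bi-algebraic point usually carries no complex multiplication, and the Andr\'e--Oort conjecture says nothing about it. For this reason Desrousseaux, M.~Tretkoff and P.~Tretkoff \cite{DTT} had to assume a case of Pink's conjecture in order to treat hypergeometric functions of several variables. Lam and Tripathy \cite{LT} had to assume the Zilber--Pink conjecture in their study of attractor points. Related questions for non-arithmetic ball quotients are discussed by Baldi and Ullmo \cite{BU}.

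Our purpose is to prove the prediction unconditionally, for every $W$ and in every dimension. The map $p_W$ takes its values in a Hermitian symmetric domain $X_W$, a product of real factors of the Mumford--Tate domain of $A$ (see Lemma \ref{types}). We show (see Theorem \ref{main}) that \emph{if the bi-algebraic points are Zariski dense in $S$ then the image of $p_W$ contains an open subset of $X_W$; if moreover $p_W$ is generically immersive, then $X_W$ uniformizes a Shimura variety dominated by $S$, so that the monodromy group is an arithmetic lattice.} This amounts to a case of the Zilber--Pink conjecture, concerning the special subvarieties that lie in the leaves of the natural foliations of a Shimura variety (see Corollary \ref{zp}). No degeneration of $A$ is required.

The proof follows the method of Pila and Zannier \cite{PZ}. W\"ustholz's theorem on periods shows that a subspace which is algebraic in both singular and de Rham cohomology is cut out by endomorphisms, and this applies to $F^1_sW$ at a bi-algebraic point (see Proposition \ref{crit}). The step that was missing is a bound for the height of $s$. We get it by estimating the Arakelov degree of $F^1_sW$ in two ways. From below it controls the Faltings height, because $\det F^1W$ is a big line bundle (see Proposition \ref{lower}). From above it is very small, because $F^1_sW$ is a sum of eigenspaces on which the polarization is definite: although $A_s$ is not a CM variety, the determinant of such a space is tied by Hodge classes to the cotangent space of a CM variety, and these classes are integral at every finite place (see Lemma \ref{integral} and Proposition \ref{upper}). The use of $p$-adic Hodge theory to compare lattices is in the spirit of Kisin \cite{Ki} and of Pila--Shankar--Tsimerman \cite{PST}. The averaged Colmez formula and the estimates of Masser--W\"ustholz then give large Galois orbits, as in \cite{Ts} (see Theorem \ref{lgo}). We conclude with the counting and functional transcendence arguments of Habegger--Pila \cite{HP} and Daw--Ren \cite{DR}. Among earlier results on unlikely intersections, those on curves in $\mathcal A_2$ and abelian surfaces with a CM elliptic factor are close in nature: see Daw--Orr \cite{DO}, where the curve has to degenerate, and the preprint \cite{OAI} for arbitrary Hodge generic curves.

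Finally, we turn to the Schwarz maps of Deligne and Mostow. We determine the Zariski closure of any set of bi-algebraic points (see Theorem \ref{schwarz}). We deduce that the algebraic points where an Appell--Lauricella function of ball type takes a non-zero algebraic value are Zariski dense only if its monodromy group is arithmetic (see Theorem \ref{lauricella}), and we remove the Zilber--Pink hypothesis from the theorem of Lam and Tripathy (see Theorem \ref{attractor}).

\section{Bi-algebraic points: definitions and reductions}
Let $S$ be a smooth irreducible variety over $\Qb$ and let $A\to S$ be an abelian scheme of relative dimension $g$. We trivialize the first integral cohomology over $\widetilde S$, call $\Lambda$ its fibre and put $H=\Lambda\otimes\Q$. Let $G\subset \mathrm{GL}(H)$ be the generic Mumford--Tate group. Let $X$ be the $G(\R)^+$-conjugacy class containing the Hodge structures of the fibres, and $\check X$ its compact dual. We write $h_x$ and $F^1_x$ for the Hodge structure and the filtration given by $x\in X$.

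Isogenies and finite \'etale coverings of $S$ are harmless for our purposes. We therefore assume that $A$ has a principal polarization and a level $3$ structure, and that the monodromy lies in $G(\Q)$. The polarization is a symplectic form $\psi$ on $\Lambda$, normalized so that $i\psi(w,\bar w)>0$ for $w\neq0$ of type $(1,0)$. Let $\Gamma\subset G(\Q)$ be the stabilizer of $X$, $\Lambda$, $\psi$ and the level structure, and let
$$\pi\colon X\to \Sh=\Gamma\backslash X$$
be the uniformization. The connected Shimura variety $\Sh$ is defined over $\Qb$ and is finite over the Siegel moduli space. It carries an abelian scheme, still denoted $A$, and the given one is its pull-back along a morphism $S\to\Sh$. The closure of the image of $S$ is Hodge generic.

\subsection{Summands and their period maps}
Write $G^{\rm ad}=\prod_{i\in I}G_i$ with $G_i$ simple over $\Q$. Let $J$ be the set of non-compact simple factors of $G^{\rm ad}_\R$ and let $\g_j\subset\End(H_\R)$, $j\in J$, be their Lie algebras. Then $X=\prod_{j\in J}X_j$ with $X_j$ irreducible, and there is a natural surjection $J\to I$.

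For $E\subset I$ let $X(E)$ be the product of the $X_j$ with $j$ above $E$. Let $\Sh_E$ be the quotient of $X(E)$ by the image of $\Gamma$ in $\prod_{i\in E}G_i$. The map $\Sh\to\Sh_E\times\Sh_{I\setminus E}$ is a finite \'etale covering defined over $\Qb$.

\begin{defn}
A \emph{summand} is a subspace $W\subset H_{\Qb}$ which is stable under $G_{\Qb}$. Its \emph{period map} is $p_W(s)=F^1_sW:=F^1_s\cap W_\C$. A point $s\in S(\Qb)$ is \emph{bi-algebraic} if $F_s^1W$ is spanned by elements of $W$. We denote by $J_W$ the set of those $j\in J$ such that $\g_j$ acts non-trivially on $W_\C$, by $I_W$ its image in $I$, and we set $X_W=\prod_{j\in J_W}X_j$.
\end{defn}

Since $G$ is reductive, summands are the same as images of elements of $\End(A)\otimes\Qb$. Since the monodromy is rational, being bi-algebraic does not depend on the lift of $s$ to $\widetilde S$.

\begin{lemma}\label{types}
At most one $\g_j$ acts non-trivially on an irreducible summand. For any summand $W$ the map $x\mapsto F^1_xW$ factors through $X_W$ and extends to a closed embedding $\check X_W\hookrightarrow \Gr(W)$ defined over $\Qb$. For $j\in J_W$ the space $F^1_xW$ is not stable under $\g_j$.
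\end{lemma}
\begin{proof}
The differential of the Hodge cocharacter of $x$ has the form $\mu_0+\sum_{j\in J}\mu_j$, where $\mu_0$ is central and independent of $x$, and $0\neq\mu_j\in\g_{j,\C}$. It has only two eigenvalues on $H_\C$. An irreducible summand $U$ is a tensor product of irreducible representations of the simple ideals of $\Lie G_\C$, and $\mu_j$ has at least two distinct rational eigenvalues on each non-trivial representation of $\g_{j,\C}$. This gives the first claim.

If no $\g_j$ acts, then $F^1_xU$ is constant, equal to $0$ or $U_\C$. If $\g_j$ acts, then $F^1_xU$ depends only on $x_j$ and is not stable under $\g_j$. Its stabilizer in $\g_{j,\C}$ contains the maximal parabolic subalgebra attached to $x_j$, hence is equal to it. So $\check X_j$ is identified with a closed orbit in $\Gr(U)$. Now decompose $W$ into irreducible summands.
\end{proof}

Thus $s=\pi(x)\in \Sh(\Qb)$ is bi-algebraic exactly when $x_j\in\check X_j(\Qb)$ for all $j\in J_W$. We shall regard $p_W$ as a map to $X_W$.

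\subsection{Periods and endomorphisms}
The input from transcendence theory is the following consequence of the analytic subgroup theorem \cite{Wu}; see \cite[Prop. 2]{SW} or \cite{HW}.

\begin{thm}[W\"ustholz]\label{wus}
Let $B$ be an abelian variety over $\Qb$ and $R=\End(B)\otimes\Qb$. Integration defines an injective map
$$H^1_\dr(B)\otimes_R H_1(B(\C),\Qb)\longrightarrow\C,$$
and the image of this map does not contain $2\pi i$.
\end{thm}

The Mumford--Tate group commutes with $R$, so it acts on the source. Hence, for $\omega_l\in H^1_\dr(B)$ and $\gamma_l\in H_1(B(\C),\Qb)$,
\begin{equation}\label{transport}
\sum_l\int_{\gamma_l}\omega_l=0\quad\Longrightarrow\quad \sum_l\int_{m\gamma_l}\omega_l=0\quad\text{for all } m\in\MT(B)(\Qb).
\end{equation}
The next statement is essentially known (compare \cite{SW} and \cite{KSV}).

\begin{propose}\label{crit}
For $s\in S(\Qb)$ the following are equivalent:
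\begin{enumerate}
\item $s$ is bi-algebraic;
\item $F^1_sW$ is the image of an element of $\End(A_s)\otimes\Qb$.
\end{enumerate}
In this case $F^1_sW$ is stable under $\MT(A_s)$.
\end{propose}
\begin{proof}
As $W$ is the image of an element of $\End(A_s)\otimes\Qb$, the space $F^1_sW$ is always defined over $\Qb$ in de Rham cohomology. Under (1) its annihilator in homology is defined over $\Qb$ too, and it is stable under $\MT(A_s)$ by \eqref{transport}. So $F^1_sW$ is a subrepresentation defined over $\Qb$. The group $\MT(A_s)$ is reductive with commutant $\End(A_s)\otimes\Q$, whence (2). The converse is clear.
\end{proof}

\subsection{Pairs and their projections}
By Lemma \ref{types} our problem depends only on the image of $S$ in $\Sh$ and on the set $J_W$. It is convenient to keep just these data.

\begin{defn}
A \emph{pair} $(V,J')$ consists of a Hodge generic, irreducible, closed subvariety $V$, defined over $\Qb$, of some $\Sh$ as above, and of a subset $J'\subset J$. We write $X=X'\times X''$ with $X'=\prod_{j\in J'}X_j$, and accordingly $x=(x',x'')$ and $X(E)=X'(E)\times X''(E)$. The summand of the pair is the sum $W$ of the $G$-isotypic components of $H_{\Qb}$ on which some $\g_j$ with $j\in J'$ acts non-trivially; thus $J_W=J'$.

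The pair is \emph{dense} if its bi-algebraic points are Zariski dense in $V$. It is \emph{immersive} (resp.\ \emph{submersive}) if $\pi^{-1}(V)\to X'$ is an immersion (resp.\ a submersion) at a general point.
\end{defn}

The differential of $\pi^{-1}(V)\to X'$ is the Kodaira--Spencer map of $W$, which is algebraic. Its rank is therefore constant over a dense Zariski open subset of $V$. For $E\subset I$ let $V_E$ be the closure of the image of $V$ in $\Sh_E$. We say that $V_E$ is immersive or submersive if it is so over $X'(E)$.

\begin{lemma}\label{project}
Let $(V,J')$ be a dense pair and $E\subset I$. There is a dense pair with adjoint group $\prod_{i\in E}G_i$ and domain $X'(E)\times X''(E)$ whose variety is a finite covering of $V_E$.
\end{lemma}
\begin{proof}
Choose a special point $y\in\Sh_{I\setminus E}$ and an irreducible component $V^\flat\subset\Sh$ of the inverse image of $V_E\times\{y\}$. The map $V^\flat\to V_E$ is finite and surjective. Special points are algebraic both in the Shimura variety and in the compact dual. Hence a point of $V^\flat$ is bi-algebraic as soon as its image in $V_E$ comes from a bi-algebraic point of $V$, and such points are dense in $V^\flat$.

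The generic Mumford--Tate group of $V^\flat$ maps onto $\prod_{i\in E}G_i$ and has commutative image in the remaining factors. So its adjoint group is $\prod_{i\in E}G_i$ and its domain is $X(E)$. Lift $V^\flat$ to the corresponding Shimura variety.
\end{proof}

\section{Heights of bi-algebraic points: large Galois orbits}
The letter $c$ stands for a positive constant which may change from line to line. In \S\S\ref{sec:recall}--\ref{sec:def} it depends only on the dimension of the abelian varieties; afterwards it may depend on the pair.

\subsection{Arakelov degrees}\label{sec:recall}
Let $B$ be a semistable abelian variety over a number field $k$ and let $\psi$ be a polarization of $H^1(B,\Q)$ defined over $k$. The space $\Omega_B=H^0(B,\Omega^1)$ contains the lattice of N\'eron differentials. For every $\tau\colon k\to\C$ it carries the norm $\|\omega\|^2_\tau=i\psi^\tau(\omega,\bar\omega)$. For a subspace $M\subset\Omega_B$ we denote by $\adeg M$ the Arakelov degree of $M$ with the induced lattice and norms, divided by $[k:\Q]$. It is unchanged by extensions of $k$. Multiplying $\psi$ by $m\in\Q_{>0}$ adds $-\frac12\dim M\log m$ to it.

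If $\varphi\colon L\to L'$ is a non-zero map of Hermitian line bundles over $\mathcal O_k$ which respects the lattices, the product formula gives
\begin{equation}\label{slope}
\adeg L\leq\adeg L'+\frac1{[k:\Q]}\sum_\tau\log\|\varphi\|_\tau .
\end{equation}
We write $h_F$ for the stable Faltings height, and we shall use three known results. The first is due to Bost (see \cite{Bo}, and \cite{Ga} for explicit constants).

\begin{thm}\label{bost}
If $\psi$ is dual to the Riemann form of an ample line bundle $L$, then every subspace $M\subset \Omega_B$ satisfies
$$\adeg M\leq c\max\bigl(1,h_F(B),\log h^0(B,L)\bigr).$$
\end{thm}

The second is \cite[Cor. 3.3]{Ts}. It rests on the averaged Colmez formula of \cite{AGHM} and \cite{YZ}.

\begin{thm}\label{colmez}
If $B$ has complex multiplication by the maximal order of a CM field $K$ of degree $2\dim B$, then $h_F(B)\leq c_\epsilon|\mathrm{disc}\,K|^\epsilon$ for every $\epsilon>0$.
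\end{thm}

The third combines the endomorphism estimate of Masser--W\"ustholz (\cite{MW}, see also \cite{GR}) with Masser's matrix lemma \cite{Ma}.

\begin{thm}\label{mw}
Let $B$ be principally polarized over $k$ and $Q=\max(2,h_F(B),[k:\Q])$. Then $\End(B_{\Qb})$ has a $\Z$-basis whose elements $f$ satisfy $\Tr(ff^\dagger)\leq Q^c$, where $\dagger$ is the Rosati involution. For any embedding of $k$, a Siegel reduced period matrix of $B$ has entries bounded by $Q^c$.
\end{thm}

\subsection{Integrality of Hodge classes}
We need the following at all primes, with no restriction on ramification.

\begin{lemma}\label{integral}
Let $B$, $B'$ be abelian varieties over $\Qb$ with everywhere good reduction, and let $t\colon H^r(B,\Z)\to H^r(B',\Z)$ be a morphism of Hodge structures. Then $t$ induces a $\Qb$-linear map $t_\dr\colon H^r_\dr(B)\to H^r_\dr(B')$, and each Galois conjugate of $t_\dr$ comes from a morphism of Hodge structures between the conjugate varieties. At each finite place, $t_\dr$ respects the lattices given by the de Rham cohomology of the smooth models.
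\end{lemma}
\begin{proof}
The map $t$ is a Hodge class on $B\times B'$, so the first assertion is Deligne's theorem \cite{De}. Fix an embedding $\Qb\hookrightarrow\C_p$. The \'etale realization $t_p$ is $t\otimes\Z_p$, hence it respects the $\Z_p$-lattices. By the theorem of Blasius and Wintenberger \cite{Bl}, the $p$-adic comparison isomorphism carries $t_p$ to $t_\dr$. Thus $t_p$ is a morphism between the pairs
$$\bigl(H^r_{\text{\'et}}(-,\Z_p),\ H^r_\dr(-)\otimes B^+_\dr\bigr)$$
attached to $B$ and $B'$.

By Fargues' theorem \cite[Thm. 4.28]{BMS}, such pairs are equivalent to finite free Breuil--Kisin--Fargues modules. The crystalline cohomology of an abelian variety has no torsion, so the modules in question are the $A_{\inf}$-cohomology groups $H^r_{A_{\inf}}$ of the smooth models \cite[Thm. 14.5]{BMS}. Their base change along $\theta\colon A_{\inf}\to\mathcal O_{\C_p}$ is integral de Rham cohomology \cite[Thm. 14.3]{BMS}, and this identification agrees with the reduction of the $B_\dr^+$-lattice modulo $\ker\theta$ \cite[Thm. 6.6]{CK}. Therefore the morphism of modules defined by $t_p$ reduces to an integral map which equals $t_\dr$ after inverting $p$.
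\end{proof}

\subsection{Definite eigenspaces}\label{sec:def}
This is the main estimate of the paper. Neither the height nor the field of definition of the abelian variety appears in it.

\begin{propose}\label{upper}
Let $A$ be a principally polarized abelian variety of dimension $g$ over $\Qb$. Let $u\in\End(A)$ be such that $\Q[u]$ is stable under the Rosati involution, and suppose that the matrix of $u$ in some symplectic basis of $\Lambda=H^1(A,\Z)$ has entries bounded by $Q\geq2$. Let $M$ be a sum of eigenspaces of $u$ in $H^1_\dr(A)$ which is contained in $\Omega_A$. Then
$$\adeg M\leq c_\epsilon Q^\epsilon\qquad\text{for every }\epsilon>0,$$
with $c_\epsilon$ depending only on $g$ and $\epsilon$.
\end{propose}
\begin{proof}
Let $r=\dim M>0$. The algebra $K=\Q[u]$ has a positive involution. It is therefore a product of totally real and CM fields $K_i$, on which the involution is complex conjugation, and the corresponding decomposition $\Lambda_\Q=\bigoplus H_i$ is orthogonal. The discriminant $\delta$ of the minimal polynomial of $u$ satisfies $0<|\delta|\leq Q^c$ and $\delta\mathcal O_K\subset\Z[u]$. Moreover $|\mathrm{disc}\,K_i|\leq|\delta|$.

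Let $H^\flat$ be the sum of those $H_i$ which contribute an eigenspace to $M$. An eigenspace of type $(1,0)$ is not stable under complex conjugation, so the fields $K_i$ involved are CM fields. Put $\Lambda^\flat=\Lambda\cap H^\flat$, and let $B$ be the quotient of $A$ with $H^1(B,\Z)=\Lambda^\flat$, polarized by the restriction of $\psi$. Then $M\subset\Omega_B\subset\Omega_A$, with the same norms. The projector onto $H^\flat$ multiplied by $\delta$ is induced by a homomorphism $B\to A$, so it respects N\'eron differentials. By \eqref{slope}, the degree of $M$ in $\Omega_A$ exceeds its degree in $\Omega_B$ by at most $r\log|\delta|$. We may thus work with $B$.

\emph{Step 1: $B$ has potentially good reduction everywhere.} Suppose that the semistable reduction at some place has a non-trivial torus. Raynaud's uniformization lifts it to a torus $T$, with a $K$-equivariant inclusion $\Lie T\subset\Lie B$. Since $\Lie T$ is obtained by extension of scalars from the rational $K$-module $X_*(T)\otimes\Q$, all the embeddings of some $K_i$ occurring in $H^\flat$ appear in $\Omega_B$. But $K_i$ has an embedding whose eigenspace is of type $(1,0)$. The eigenspace of the conjugate embedding is of type $(0,1)$ and does not meet $\Omega_B$. This is a contradiction.

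\emph{Step 2: an auxiliary CM variety.} On each $H_i\subset H^\flat$ the form $\psi$ is the trace of a non-degenerate skew-Hermitian form over $K_i$. Among the vectors of a $\Q$-basis and their pairwise sums there is a non-isotropic one. Take it, pass to the orthogonal complement of its $K_i$-span, and repeat. This is a bounded number of operations of linear algebra on data bounded by $Q^c$. We obtain an orthogonal decomposition $H^\flat=\bigoplus_l Kv_l$, where each $v_l$ lies in some $\Lambda\cap H_i$ and has coordinates bounded by $Q^c$. The lattice
$$\Lambda'=\bigoplus_l\delta\,\mathcal O_Kv_l$$
has index at most $Q^c$ in $\Lambda^\flat$.

Each $Kv_l\otimes\C$ is an orthogonal sum of eigenlines for the Hermitian form $i\psi(w,\bar w)$. Give type $(1,0)$ to the positive lines and type $(0,1)$ to the negative ones. This defines a Hodge structure $h'$ on $\Lambda'$, polarized by $\psi$ and commuting with $K$. It is the first cohomology of a product $B'$ of abelian varieties with complex multiplication by the rings $\mathcal O_{K_i}$. In particular $B'$ is defined over $\Qb$ and has potentially good reduction.

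Let $h$ be the Hodge structure of $B$. Every eigenspace of $u$ in $H^\flat_\C$ has the same Hodge numbers for $h$ and for $h'$, because in both cases they are the signature of $i\psi(w,\bar w)$. So the eigenvalues occurring in $M$ define an $r$-dimensional subspace $M'\subset\Omega_{B'}$. The form $\psi$ is integral on $\Lambda'$, of determinant at most $Q^c$. Hence its dual, multiplied by an integer at most $Q^c$, is the Riemann form of an ample line bundle with $h^0\leq Q^c$. Theorems \ref{bost} and \ref{colmez} give
\begin{equation}\label{cmbound}
\adeg M'\leq c_\epsilon Q^\epsilon .
\end{equation}

\emph{Step 3: Hodge classes between $B$ and $B'$.} Let $F$ be the splitting field of the minimal polynomial of $u$, and let $e\in F[u]$ be the projector of $H^\flat_F$ onto the sum of the eigenspaces which make up $M$. Put $P=\bigwedge^re$. A Galois conjugate of $P$ is the $r$th exterior power of the projector onto another sum of eigenspaces $N$, of dimension $r$. It has rank one, with image $\det N$, and it commutes with both $h$ and $h'$. By Step 2, $h$ and $h'$ act on $\det N$ by the same character. Therefore each conjugate of $P$ intertwines $h$ and $h'$ on $\bigwedge^rH^\flat_\C$.

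The field $F$ has degree at most $(2g)!$. It has a $\Q$-basis $(\beta_b)$ made of monomials of bounded degree in the eigenvalues of $u$; these are algebraic integers whose conjugates are bounded by $Q^c$. By Lagrange interpolation and Cramer's rule there is an integer $0<m\leq Q^c$ such that
$$mP=\sum_b\beta_bt_b,$$
where the $t_b$ are rational, are bounded by $Q^c$ for the Euclidean norm of the given basis, and map $\bigwedge^r\Lambda^\flat$ into $\bigwedge^r\Lambda'$. Each $t_b$ is a linear combination of conjugates of $P$. It is thus a morphism of Hodge structures $H^r(B,\Z)\to H^r(B',\Z)$.

\emph{Step 4: comparison of degrees.} Put $\varphi=\sum_b\beta_bt_{b,\dr}$. Over $\C$ this map is $mP$, so it restricts to an isomorphism $\det M\to\det M'$. By Step 1 and Lemma \ref{integral} it respects integral de Rham cohomology at all finite places. The N\'eron differentials are a direct factor of the latter, so $\varphi$ respects the lattices of $\det M$ and $\det M'$.

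Let $t_b^\dagger$ be the adjoint of $t_b$ for the bilinear forms induced by $\psi$. The rational number $\Tr(t_b^\dagger t_b)$ is bounded by $Q^c$. It can be computed in de Rham cohomology, so it is the same for all conjugates of $t_{b,\dr}$. These conjugates are morphisms of polarized Hodge structures, and for such a morphism this trace is the square of the Hilbert--Schmidt norm for the Hodge metrics. Hence $\|\varphi\|_\tau\leq Q^c$ for every $\tau$. Now \eqref{slope} gives $\adeg M\leq\adeg M'+c\log Q$, and \eqref{cmbound} completes the proof.
\end{proof}

\subsection{Positivity}
In the rest of this section we fix a pair $(V,J')$ with summand $W$. We also fix a number field $k$, to be enlarged finitely many times, over which $V$, $A$ and the de Rham realization of $W$ are defined.

\begin{propose}\label{lower}
If the pair is immersive, there is a dense open subset $V^\circ\subset V$ such that
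$$h_F(A_s)\leq c\max\bigl(1,\adeg F^1_sW\bigr)\qquad\text{for all }s\in V^\circ(\Qb).$$
\end{propose}
\begin{proof}
We may assume $\dim V>0$. By Gabber's lemma \cite{DeG} and resolution of singularities, there are a smooth projective variety $\bar S$, a simple normal crossing divisor $D$, a dominant generically finite map $\bar S\setminus D\to V$, and a projective model of $\bar S$ over $\mathcal O_k$ on which the pull-back of $A$ extends to a semiabelian scheme. Let $\mathcal E$ be its bundle of invariant differentials. The fibre of $\mathcal E$ along the closure of a point $s\notin D$ is the N\'eron lattice of $A_s$.

Endomorphisms extend to the semiabelian scheme over $\bar S$ \cite[I.2.7]{FC}. Hence $F^1W$ extends to a direct factor of $\mathcal E_{\bar S}$. Let $r$ be its rank and $L$ its determinant. If $q$ is a local equation of $D$, the Hodge norms of local sections of $\mathcal E_{\bar S}$ and of its dual are $O(|\log|q||^c)$ near $D$ (see \cite{Sch} and \cite[V.4]{FC}).

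By Griffiths' formula, the curvature of $L$ on a tangent vector $\xi$ is a positive multiple of $\|dp_W(\xi)\|^2$. So the local weights of the Hodge metric on $L$ are plurisubharmonic outside $D$, and strictly so at a general point. Such a weight $\phi$ is $O(\log|\log|q||)$. The maximum principle, applied to $\phi+\eta\log|q|$ with $\eta\to0^+$, shows that $\phi$ is locally bounded above. Thus the metric extends to a singular metric on $L$ whose curvature current is positive, and is smooth and strictly positive on an open set. By \cite[Thm. 1.2]{Bou} the line bundle $L$ is big.

Fix an ample line bundle $\mathcal H$ on the model, with a smooth Hermitian metric such that the associated height $h$ is at least $1$. Since $L$ is big, for some $m>0$ there is a non-zero map
$$\ell\colon\mathcal H_{\bar S}\longrightarrow L^{\otimes m}\subset\bigl(\textstyle\bigwedge^r\mathcal E_{\bar S}\bigr)^{\otimes m}.$$
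After multiplication by an integer it extends to the model. At an archimedean place, $\log\|\ell\|\leq c\log(2+\lambda_D)$, where $\lambda_D\geq 0$ is a Weil function of $D$. The mean of $\lambda_D$ over the conjugates of $s$ is at most $ch(s)$. By \eqref{slope} and the concavity of the logarithm we get
$$h(s)\leq m\adeg F^1_sW+c\log(2+h(s))$$
for $s$ outside $D$ and the zeros of $\ell$. Hence $h(s)\leq c\max(1,\adeg F^1_sW)$. The logarithmic estimates for $\det\mathcal E$ show in the same way that $h_F(A_s)\leq ch(s)$. Take for $V^\circ$ a dense open set contained in the image of these points.
\end{proof}

\subsection{Galois orbits}
Choose a symplectic basis of $\Lambda$. There is a semialgebraic set $\cF\subset X$ such that $\pi|_\cF$ is surjective and definable in $\R_{\rm an,exp}$, and such that $\cF$ lies in finitely many $\mathrm{Sp}_{2g}(\Z)$-translates of Siegel's fundamental domain (see \cite{KUY1} and \cite{Or}). For $s\in V(\Qb)$ put
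$$d(s)=[k(s):k],\qquad Q(s)=\max(2,h_F(A_s),d(s)).$$

\begin{lemma}\label{smallu}
Let $s\in V(\Qb)$ be bi-algebraic and let $x\in\cF$ lie over $s$. There is $u\in\End(A_s)$, with matrix entries bounded by $Q(s)^c$, such that $\Q[u]$ is stable under the Rosati involution and $F^1_xW$ is a sum of eigenspaces of $u$.
\end{lemma}
\begin{proof}
By the second part of Theorem \ref{mw}, the Hodge norm at $x$ and the Euclidean norm of $\Lambda_\R$ differ by a factor at most $Q(s)^c$. By the first part, $\End(A_s)$ then has a basis of matrices bounded by $Q(s)^c$. By linear algebra the centre $Z$ of $\End(A_s)\otimes\Q$ is also spanned by integer matrices bounded by $Q(s)^c$.

Let $Z_0$ be the centre of $\End_G(H)$. It is a subalgebra of $\End(A_s)\otimes\Q$ which does not depend on $s$. The algebra $K=Z\cdot Z_0$ is commutative and stable under the Rosati involution, hence semisimple. A linear combination of its spanning matrices with bounded integer coefficients separates its characters, of which there are at most $2g$. This gives $u$ with $\Q[u]=K$.

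The eigenspaces of $Z_0$ are the isotypic components of $G$, so $W$ is a sum of some of them. The eigenspaces $H_\chi$ of $Z$ are the isotypic components of $\MT(A_s)$. By Proposition \ref{crit}, $F^1_xW$ is the sum of its intersections with the $H_\chi$. If one such intersection is non-zero, then all of $H_\chi$ has type $(1,0)$, and the intersection is $W\cap H_\chi$. So $F^1_xW$ is a sum of eigenspaces of $K$.
\end{proof}

\begin{thm}\label{lgo}
The set of bi-algebraic points of a pair is stable under $\mathrm{Gal}(\Qb/k)$. If the pair is immersive, there is a dense open subset $V^\circ\subset V$ whose bi-algebraic points satisfy
$$Q(s)\leq c\,d(s).$$
In particular only finitely many of them have degree below a given bound.
\end{thm}
\begin{proof}
Condition (2) of Proposition \ref{crit} can be read in de Rham cohomology, so it is preserved by conjugation over $k$. Take $V^\circ$ as in Proposition \ref{lower}. By Lemma \ref{smallu} we may apply Proposition \ref{upper} to $M=F^1_sW$, with $Q(s)^c$ in place of $Q$. For $\epsilon$ small enough we obtain
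$$h_F(A_s)\leq c\max\bigl(1,\adeg F^1_sW\bigr)\leq c\,Q(s)^{1/2}.$$
This implies $Q(s)\leq cd(s)$. The last claim is the Northcott property of the Faltings height.
\end{proof}

\section{Zariski density: from point counting to arithmeticity}

\subsection{Functional transcendence}
For an irreducible subvariety $Z\subset\Sh$ let $\langle Z\rangle$ be the smallest weakly special subvariety containing it, and put $\delta(Z)=\dim\langle Z\rangle-\dim Z$. For an irreducible analytic germ $U\subset X$ let $U^{\rm Zar}$ be its Zariski closure in $\check X$. The Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Thm. 1.1]{MPT}, applied inside $\langle Z\rangle$, reads as follows.

\begin{thm}\label{as}
If $Z$ is the Zariski closure of $\pi(U)$, then $\delta(Z)\leq\dim U^{\rm Zar}-\dim U$.
\end{thm}

An irreducible subvariety of $V$ is \emph{weakly optimal} if every strictly larger one has strictly larger $\delta$. Daw and Ren \cite[Prop. 6.3]{DR} deduce from Theorem \ref{as} the following finiteness.

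\begin{thm}\label{dr}
Given $V$, there are finitely many connected Shimura subdomains $Y\subset X$, with splittings $Y=Y_1\times Y_2$ coming from decompositions of their adjoint groups over $\Q$, such that for any weakly optimal $Z\subset V$ one has $\langle Z\rangle=\pi(Y_1\times\{y_2\})$ for one of them and some $y_2\in Y_2$.
\end{thm}

For $E\subset I$ let $f(E)=\dim V-\dim V_{I\setminus E}$ be the dimension of a general fibre of $V\to V_{I\setminus E}$.

\begin{lemma}\label{germ}
There is a dense open subset $V^\circ\subset V$ with the following property. For every irreducible analytic germ $U\subset\pi^{-1}(V^\circ)$ of positive dimension there is a non-empty $E\subset I$ such that $U$ projects to a point of $X(I\setminus E)$ and
$$\dim X(E)-f(E)\leq\dim U^{\rm Zar}-\dim U.$$
\end{lemma}
\begin{proof}
Remove from $V$ the subvarieties $\pi(Y)$ of Theorem \ref{dr} with $Y\neq X$; they do not contain $V$, which is Hodge generic. For each $E$, remove also the points where the fibre of $V\to V_{I\setminus E}$ has local dimension greater than $f(E)$.

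Let $Z$ be the Zariski closure of $\pi(U)$. Let $Z'\subset V$ be maximal among the irreducible subvarieties which contain $Z$ and satisfy $\delta(Z')\leq\delta(Z)$. It is weakly optimal and meets $V^\circ$. Hence $\langle Z'\rangle=\pi(X(E)\times\{y\})$ for some $E$, which is non-empty since $\dim Z'>0$. Then $Z'$ lies in a fibre over $V_{I\setminus E}$, so $U$ projects to a point and $\dim Z'\leq f(E)$. We find $\dim X(E)-f(E)\leq\delta(Z')\leq\delta(Z)$, and Theorem \ref{as} applies.
\end{proof}

\subsection{Immersive pairs}
We use the Pila--Wilkie theorem in the form given by Habegger and Pila \cite[Cor. 7.2]{HP}. Heights are multiplicative here.

\begin{thm}\label{pw}
Let $\mathcal Z\subset\R^a\times\R^b$ be definable in $\R_{\rm an,exp}$, and let $\nu\geq1$ and $\epsilon>0$. There is a constant $C$ with the following property. Suppose that, for some $T\geq 1$, the points $(y,z)\in\mathcal Z$ such that the coordinates of $y$ have degree at most $\nu$ and height at most $T$ give more than $CT^\epsilon$ distinct values of $z$. Then there is a real analytic path $(y(t),z(t))$ in $\mathcal Z$ with $y(t)$ semialgebraic and $z(t)$ non-constant.
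\end{thm}

\begin{propose}\label{core}
Let $(V,J')$ be a dense immersive pair such that $J'\to I$ is surjective. Then $J'=J$ and $V=\Sh$.
\end{propose}
\begin{proof}
We use induction on the cardinality of $I$, the case $I=\emptyset$ being trivial. Let $I\neq\emptyset$. Then $\dim V>0$: otherwise $V$ is a Hodge generic bi-algebraic point, so $F^1W$ is stable under $G$ by Proposition \ref{crit}, against Lemma \ref{types}. Let $V^\circ$ be a smooth dense open subset, defined over $k$, on which Theorem \ref{lgo} and Lemma \ref{germ} hold.

\emph{Step 1: counting.} Let $\mathcal Z$ be the set of all $((y,u),x)\in (\check X'\times\End(H_\R))\times\cF$ such that
\begin{enumerate}
\item $\pi(x)\in V^\circ$ and $y=x'$;
\item $u$ commutes with $h_x$;
\item $u$ centralizes none of the $\g_j$, $j\in J$.
\end{enumerate}
This set is definable. As coordinates on $\check X'\subset\Gr(W)$ we take the real and imaginary parts of affine Pl\"ucker coordinates.

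Let $s\in V^\circ$ be bi-algebraic of degree $d$, let $x\in\cF$ lie over it, and let $u$ be given by Lemma \ref{smallu}. We claim that $((x',u),x)\in\mathcal Z$. Only (3) needs proof. If the rational matrix $u$ centralized $\g_j$, it would centralize the $\Q$-simple ideal containing $\g_j$, hence some $\g_{j'}$ with $j'\in J'$. Then $\g_{j'}$ would preserve the eigenspaces of $u$, hence $F^1_xW$, against Lemma \ref{types}.

By Theorem \ref{lgo} the entries of $u$ are bounded by $cd^c$. As $F^1_xW$ is a sum of eigenspaces of $u$, the coordinates of $x'$ have bounded degree and height at most $cd^c$. The same holds for each of the $d$ conjugates of $s$, and $d$ can be taken arbitrarily large. Theorem \ref{pw} thus yields a real analytic path $((x'(t),u(t)),x(t))$ in $\mathcal Z$ with $x(t)$ non-constant and $(x'(t),u(t))$ semialgebraic.

Extend this path holomorphically to a small complex disc. Then $x(t)$ describes an irreducible germ $U\subset\pi^{-1}(V^\circ)$ of dimension one. The Zariski closure $\Sigma$ of the points $(x'(t),u(t))$ in $\check X'\times\End(H_\C)$ is irreducible of dimension at most one. By analytic continuation, $u(t)$ preserves $F^1_{x(t)}$ for all $t$.

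\emph{Step 2: the Zariski closure of $U$.} Let $E$ be given by Lemma \ref{germ} and let $x_0$ be the image of $U$ in $X(I\setminus E)$. Put $n'=\dim X'(E)$ and $n''=\dim X''(E)$. We claim that
\begin{equation}\label{zar}
\dim U^{\rm Zar}\leq\max(1,n'').
\end{equation}
If $n''=0$, then $x(t)$ is determined by $x'(t)$ and $x_0$, and the claim is clear.

Let $n''>0$. To $((y,u),z)\in\Sigma\times\check X''(E)$ attach the point of $\check X$ whose components are the projection of $y$ to $\check X'(E)$, $z$ and $x_0$. Let $\mathcal Y$ be the Zariski closed subset where $u$ preserves the filtration of this point. The image of $\mathcal Y$ in $\check X$ contains $U$, so it is enough to see that $\mathcal Y\neq\Sigma\times\check X''(E)$.

Suppose equality holds. Fix a real $t$ and a factor $X_j$ of $X''(E)$. The real matrix $u(t)$ preserves $F^1_x$, hence commutes with $h_x$, for every $x\in X$ which differs from $x(t)$ only in the $j$th component. The $\g_j$-components of the differentials of these $h_x$ fill a non-trivial adjoint orbit, and their other components are constant. The differences of the elements of this orbit span a non-zero ideal of $\g_j$, that is, all of $\g_j$. So $u(t)$ centralizes $\g_j$, which contradicts (3). This proves \eqref{zar}.

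\emph{Step 3: conclusion.} Since the pair is immersive, a general fibre of $V\to V_{I\setminus E}$ is immersed in $X'(E)$, whence $f(E)\leq n'$. Lemma \ref{germ} and \eqref{zar} give
$$n''\leq n'+n''-f(E)\leq\max(0,n''-1).$$
Therefore $n''=0$ and $f(E)=\dim X(E)$. So $V$ is a component of the inverse image of $V_{I\setminus E}$, and near a general point it is the product of $X(E)$ and $V_{I\setminus E}$. In particular $V_{I\setminus E}$ is immersive. By Lemma \ref{project} and the induction hypothesis, $X''(I\setminus E)$ is a point and $V_{I\setminus E}=\Sh_{I\setminus E}$. Thus $J'=J$ and $V=\Sh$.
\end{proof}

\subsection{The general case}
\begin{propose}\label{subm}
Every dense pair is submersive.
\end{propose}
\begin{proof}
Take a counterexample with $I$ of minimal cardinality. By Lemma \ref{project}, $V_E$ is submersive for every $E\subsetneq I$. In particular $J'\to I$ is surjective. If the pair were immersive, Proposition \ref{core} would give $V=\Sh$, which is submersive.

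So the fibre $U$ of $\pi^{-1}(V)\to X'$ through a general point is a smooth germ of dimension $e>0$. Apply Lemma \ref{germ} to it. As $U$ is constant in $X'$ and in $X(I\setminus E)$, we have $\dim U^{\rm Zar}\leq\dim X''(E)$. The inequality of the lemma then gives
$$f(E)-e\geq\dim X'(E).$$
The fibre of $V\to V_{I\setminus E}$ through our point has dimension $f(E)$, and the differential of its map to $X'(E)$ has a kernel of dimension at most $e$. This map is therefore a submersion. Since $V_{I\setminus E}$ is submersive as well, so is $V$, a contradiction.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $A\to S$ be an abelian scheme over $\Qb$ and $W$ a summand, as in Section 1. Assume that the bi-algebraic points are Zariski dense in $S$.
\begin{enumerate}
\item[(a)] The period map $p_W\colon\widetilde S\to X_W$ is generically submersive.
\item[(b)] If $p_W$ is generically immersive, then $X_W=X(I_W)$ and the morphism $S\to\Sh_{I_W}$ is dominant. In particular the monodromy group acts on $X_W$ as an arithmetic lattice.
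\end{enumerate}
Conversely, if $X_W=X(I_W)$ and $S\to\Sh_{I_W}$ is dominant, then the bi-algebraic points are Zariski dense.
\end{thm}
\begin{proof}
Let $V$ be the closure of the image of $S$ in $\Sh$. Then $(V,J_W)$ is a dense pair, and (a) is Proposition \ref{subm}.

In case (b) the variety $V_{I_W}$ is immersive, because $p_W$ factors through it. Lemma \ref{project} and Proposition \ref{core} give $X_W=X(I_W)$ and $V_{I_W}=\Sh_{I_W}$. A dominant morphism of smooth varieties sends the fundamental group onto a subgroup of finite index, which proves the assertion on monodromy.

For the converse, every algebraic point of $S$ over a special point of $\Sh_{I_W}$ is bi-algebraic.
\end{proof}

\begin{remark}
The hypothesis in (b) cannot be dropped. On a Hilbert modular surface take for $W$ one of the two eigenspaces. The CM points are bi-algebraic and dense, but the monodromy does not act discretely on $X_W$.
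\end{remark}

\section{Some applications: unlikely intersections and hypergeometric functions}

\subsection{Special subvarieties inside leaves}
A decomposition $X=X'\times X''$ gives a foliation of $\Sh$ with leaves $\pi(\{x'\}\times X'')$.

\begin{cor}\label{zp}
Let $V\subsetneq\Sh$ be a Hodge generic irreducible closed subvariety over $\Qb$. Assume that $G^{\rm ad}$ is simple over $\Q$ and that $\dim V\leq\dim X'$. Then the intersection of $V$ with the union of all special subvarieties of $\Sh$ contained in a leaf is not Zariski dense in $V$, provided $X'$ is not a point.
\end{cor}
\begin{proof}
A special subvariety $Z$ contains a special point, so if it lies in $\pi(\{x'\}\times X'')$ then $x'$ is algebraic. Moreover $Z$ is defined over $\Qb$. Hence the algebraic points of $V\cap Z$ are dense in $V\cap Z$ and bi-algebraic. If the corollary failed, $V$ would give a dense pair. It would be submersive by Proposition \ref{subm}, hence immersive by the assumption on dimensions, and Proposition \ref{core} would give $V=\Sh$.
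\end{proof}

\subsection{Schwarz maps}
Let $n\geq1$ and let $\mu=(\mu_i)$ be a family of $n+3$ rational numbers with
\begin{equation}\label{ball}
0<\mu_i<1,\qquad\sum_i\mu_i=2 .
\end{equation}
Let $N$ be their least common denominator. For a configuration $x=(x_i)\in M_{0,n+3}$, normalized so that three of the points are $0,1,\infty$, let $C_x$ be the smooth projective model of
$$y^N=\prod_{x_i\neq\infty}(z-x_i)^{N\mu_i}.$$
We take for $A$ the relative Jacobian, and for $W$ the eigenspace of the covering group that contains $\omega=dz/y$. For $l$ prime to $N$ let $W_l$ be the conjugate of $W$ under $\zeta_N\mapsto\zeta_N^l$.

We recall two facts from \cite[\S\S2--3 and \S12]{DM}. First, $W_l$ has Hodge numbers
\begin{equation}\label{hodge}
\Bigl(\sum_i\langle l\mu_i\rangle-1,\ \sum_i\langle -l\mu_i\rangle-1\Bigr),
\end{equation}
where $\langle\ \rangle$ is the fractional part. In particular $F^1W=\C\omega$ and $\dim W=n+1$. Second, $p_W$ is a local isomorphism to the complex ball in $\mathbb P(W_\C)$, known as the Schwarz map. So $X_W$ is this ball. Let $\Gamma_\mu\subset\mathrm{PU}(1,n)$ be the monodromy group; we do not assume that it is discrete.

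\begin{thm}\label{schwarz}
Let $Z$ be an irreducible component of the Zariski closure of a set of bi-algebraic points of $M_{0,n+3}$. On the smooth locus of $Z$, each branch of the Schwarz map is a local isomorphism to a totally geodesic sub-ball, on which the monodromy of $Z$ acts as an arithmetic lattice.

In particular, if the bi-algebraic points are Zariski dense in $M_{0,n+3}$, then $\Gamma_\mu$ is an arithmetic lattice. Moreover, in this case, for every $l$ prime to $N$ one of the two numbers \eqref{hodge} is at most $1$.
\end{thm}
\begin{proof}
The restriction of $p_W$ to the smooth locus of $Z$ is an immersion, so Theorem \ref{main} applies. The domain attached to this restriction is a totally geodesic complex submanifold of the ball, that is, a sub-ball. This proves everything but the last claim.

Take $Z=M_{0,n+3}$. Then $J_W=\{j\}$, and $\g_{j,\C}$ acts on $W_\C$ as the full algebra $\mathfrak{sl}_{n+1}$. A Galois conjugate of this ideal acts in the same way on $W_l$, and the other simple ideals, which commute with it, act trivially. If both numbers \eqref{hodge} are positive, this conjugate is non-compact. It belongs to the same $\Q$-simple factor as $\g_j$, so it is $\g_{j,\C}$ because $X_W=X(I_W)$. Hence $W_l$ is isomorphic to $W$ or to its dual as a representation of $\g_{j,\C}$, and its Hodge numbers are $(1,n)$ or $(n,1)$.
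\end{proof}

\subsection{Exceptional sets}
Let $a,b_1,\dots,b_n,c$ be rational numbers. The Appell--Lauricella function is
$$F_D(a;b;c;x)=\frac1{\mathrm B(a,c-a)}\int_1^\infty z^{\sum b_i-c}(z-1)^{c-a-1}\prod_{i=1}^n(z-x_i)^{-b_i}\,dz .$$
We say that it is \emph{of ball type} if the exponents
$$\mu=\Bigl(c-\sum b_i,\ 1+a-c,\ b_1,\dots,b_n,\ 1-a\Bigr)$$
at $0,1,x_1,\dots,x_n,\infty$ satisfy \eqref{ball}; their sum is $2$ in any case. Its \emph{exceptional set} consists of the points $x\in M_{0,n+3}(\Qb)$ at which some branch of $F_D$ takes a non-zero algebraic value.

\begin{thm}\label{lauricella}
Let $F_D$ be of ball type. Every component of the Zariski closure of its exceptional set is as in Theorem \ref{schwarz}. In particular, the exceptional set is Zariski dense only if the monodromy group $\Gamma_\mu$ is an arithmetic lattice.
\end{thm}
\begin{proof}
It suffices to show that an exceptional point $x$ is bi-algebraic. This part of the argument is classical (see \cite{Wo}, \cite{CW} and \cite{DTT}), and we include a proof.

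The exponents are not integers, so the integral over $[1,\infty]$ is an algebraic multiple of the integral over a Pochhammer cycle. Hence there is $\gamma\in H_1(C_x,\Qb)$ with $\int_\gamma\omega=\mathrm B(a,c-a)$. Note that $0<a<1$ and $0<c-a<1$. If $c=1$, the right-hand side is $\pi/\sin\pi a$, which is excluded by Theorem \ref{wus}.

So $c$ is not an integer. Then $\mathrm B(a,c-a)=\int_{\gamma_0}\omega_0$, where $\gamma_0$ is a cycle with algebraic coefficients on a Fermat curve $C_0$, and $\omega_0\in H^1_\dr(C_0)$ spans an eigenspace of the group of diagonal automorphisms (see Rohrlich's appendix to \cite{Gr}). Let $T$ be the Mumford--Tate group of the product of the two Jacobians. It acts on the line $\C\omega_0$ by a character $\chi$. By \eqref{transport},
$$\int_\gamma m\omega=\chi(m)\,\mathrm B(a,c-a)\qquad\text{for all } m\in T(\Qb).$$
As $T$ is reductive, the projection of $\omega$ to the $\chi$-eigenspace $W_\chi$ of $T$ in $W_\C$ is non-zero. This projection preserves Hodge types, and $W_\chi$ has a single Hodge type, so $W_\chi\subset F^1_xW=\C\omega$. Therefore $F^1_xW=W_\chi$, which is defined over $\Qb$.
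\end{proof}

\begin{remark}
The argument uses that the value is non-zero and that $F^1W$ is a line. We make no claim on the algebraic zeros of $F_D$, or on parameters which are not of ball type.
\end{remark}

\subsection{Attractor points}
A Calabi--Yau manifold $Y$ of dimension $d$ is an \emph{attractor point} if there is $\gamma\in H^d(Y,\Z)$ which is orthogonal to $H^{d-1,1}$ and has a non-zero component of type $(d,0)$. For $m\geq3$, the Dolgachev Calabi--Yau manifolds are crepant resolutions of the $m$-fold cyclic coverings of $\mathbb P^{2m-3}$ branched along $2m$ hyperplanes in general position. They are parametrized by $M_{0,2m}$, and their cohomology is built from that of the curves $C_x$ with $\mu=(1/m,\dots,1/m)$.

Lam and Tripathy \cite{LT} prove, unconditionally, the following three facts. The manifold attached to $x$ is an attractor point if and only if the line $F_x^1W$ is defined over $\Q(\zeta_m)$. It is defined over $\Qb$ if and only if $x$ is. The attractor points are dense in the analytic topology. They obtain the next statement from the Zilber--Pink conjecture.

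\begin{thm}\label{attractor}
Let $m\geq5$ and $m\neq6$. The attractor points defined over $\Qb$ are not Zariski dense in the family of Dolgachev Calabi--Yau manifolds of dimension $2m-3$. Thus there is a dense Zariski open subset which contains a dense set of attractor points, none of them defined over $\Qb$.
\end{thm}
\begin{proof}
By the facts just recalled, an attractor point defined over $\Qb$ is bi-algebraic. Since $\varphi(m)>2$, there is $l$ prime to $m$ with $1<l<m-1$. The Hodge numbers \eqref{hodge} are then $2l-1$ and $2(m-l)-1$, both at least $3$. We conclude by the last claim of Theorem \ref{schwarz}.
\end{proof}

\end{document}
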